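\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\p}{\mathfrak p}
\newcommand{\Part}[1]{\bigskip\centerline{#1}\medskip}
\newcommand{\Sec}[1]{\bigskip{\large\bf #1}\par}
\newcommand{\Step}[1]{\medskip{\bf\boldmath #1}\par}

\title{Principalization of torsors in abelian extensions of CM fields}
\author{Claude}
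\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue for Tate--Shafarevich groups of the abelian
principalization theorem of Gras, Kurihara and Bosca. Let $A$ be a modular
abelian variety without complex multiplication over a totally real field $F$,
and let $K/F$ be a CM extension satisfying a Heegner hypothesis. Under a
condition on the places of $F$ above $p$, the $p$-part of the Tate--Shafarevich
group of $A$ over the whole ring class tower of $K$ is zero. For $F=\Q$ and the
classical Heegner hypothesis, the entire group is zero.

We deduce that every genus one curve with modular Jacobian over a totally real
field has a solvable point, provided that the degree of the field is odd or the
$j$-invariant is not integral. We also obtain solvable points on torsors of any
dimension, over totally real and CM fields. Local solubility is not assumed.
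\end{abstract}

\Part{A -- INTRODUCTION}

An ideal class of a number field $L$ is a locally trivial torsor under the
multiplicative group over the ring of integers, and to principalize it is to
give this torsor a point. Some finite extension always does so. The difficulty
is to take this extension abelian over a given subfield $K$. Gras \cite{Gr}
conjectured that this is possible when an infinite place of $K$ splits
completely in $L$. Kurihara \cite{Ku} proved it over $\Q$ and over imaginary
quadratic fields, and Bosca \cite{Bo} in general. Bosca first makes the class
highly divisible. He then allows ramification at an auxiliary prime, and uses
units to produce so many principal ramified ideals that no room is left for the
given class.

For torsors under an abelian variety the question is harder, since Dirichlet's
theorem has no counterpart. It is not even known whether every genus one curve
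over a number field has a point over a solvable extension. \c Ciperiani and
Wiles \cite{CW} proved this for curves over $\Q$ which have points over every
$\Q_p$, and whose Jacobian is semistable or has analytic rank at most one. Kim
\cite{Ki} recently recovered part of their theorem from Kolyvagin's conjecture,
with better control of ramification. These results concern classes in
$\Sha(E/\Q)$.

This article proves the statement which corresponds to the principality of the
maximal abelian extension: the Tate--Shafarevich group over the ring class tower
\emph{itself} vanishes. The base field is totally real, the dimension is
arbitrary, and nothing is assumed about ranks or residual representations. The
prime $2$ and primes of additive reduction are allowed. Solvable points follow.
When the variety has potentially good reduction everywhere, a base change of even
degree may destroy its uniformization by a Shimura curve. We get around this by
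moving the class to a non-Galois field of odd degree.

Several ideas are borrowed. The plan, divisibility followed by an asymptotic
count, is Bosca's. Filling up a relaxed Selmer group with Kolyvagin classes
ramified at one or two primes is the ``unramified-under-ramified principle'' of
\cite{CW}, where an anticyclotomic tower is also used to deal with large rank.
The non-vanishing argument of the Appendix follows Cornut \cite{Co} and
Cornut--Vatsal \cite{CV} (see also \cite{AN}). Sequences of auxiliary primes are
handled by an ultrafilter, as in \cite{Sw}. The main new step is Lemma 2, by
which every Selmer class comes from a twist of $A$ all of whose components carry
a CM point of infinite order. After it, neither Iwasawa theory of Selmer groups
nor any $L$-function is needed.

The method requires CM points. It therefore gives nothing over a general number
field, nor over a totally real field of even degree when the automorphic
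representation is a principal series at every finite place.

\Part{B -- MAIN THEOREM AND COROLLARIES}

Let $F$ be a totally real number field. A hat denotes finite ad\`eles.

\emph{Definition:} An abelian variety $A/F$ is \emph{modular} if a totally real
field $M$ of degree $\dim A$ embeds in $\mathrm{End}_F(A)\otimes\Q$, and the
resulting two-dimensional Galois representations are those of a cuspidal
automorphic representation $\pi$ of $\PGL_2(\mathbb A_F)$ of parallel weight two.
It \emph{has CM} if $\pi$ is induced from a quadratic extension. It is
\emph{uniformized} (by a Shimura curve over $F$) if $[F:\Q]$ is odd or if $\pi_v$
is a discrete series at some finite place $v$.

\emph{Definition:} A \emph{Heegner datum} for $A$ is a totally imaginary
quadratic extension $K/F$ with a finite set $\Sigma$ of finite places of $F$,
such that:
\begin{itemize}
\item $|\Sigma|+[F:\Q]$ is odd;
\item for $v\in\Sigma$, $K_v$ is a field, $\pi_v$ is a discrete series, and its
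Jacquet--Langlands transfer has a non-zero vector fixed by $K_v^\times$;
\item every other place of bad reduction splits in $K$.
\end{itemize}
The second condition holds, for instance, at a place of multiplicative reduction
which is inert in $K$.

\emph{Notation:} $\cR$ is the abelian extension of $K$ with group
$\widehat K^\times/K^\times\widehat F^\times\prod_{v\in\Sigma}K_v^\times$. It is
the union of the ring class fields when $\Sigma$ is empty. A \emph{layer} is a
finite subextension of $\cR/K$, and $\Sha(A/\cR)$ is the direct limit of the
groups $\Sha(A/H)$ over the layers $H$.

{\bf Main Theorem.} {\em Let $A/F$ be a modular abelian variety without CM, and
$(K,\Sigma)$ a Heegner datum for $A$. Let $p$ be a prime number such that

{\rm(a)} at least two places of $F$ above $p$ lie outside $\Sigma$, or

{\rm(b)} $F=\Q$ and $p\notin\Sigma$.

Then $\Sha(A/\cR)[p^\infty]=0$. That is, every locally trivial torsor of
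$p$-power order over a layer acquires a point over a larger layer.}

The proof also shows that the Selmer group over $\cR$ is generated by CM points;
see Section (8).

{\bf Corollary 1} ($F=\Q$). {\em Let $E/\Q$ be an elliptic curve without CM, of
conductor $N$. Let $K$ be an imaginary quadratic field in which all primes
dividing $N$ split, and $\cR$ the union of its ring class fields. Then
$\Sha(E/\cR)=0$. For squarefree $N$ and such a field $K$, one also has
$\Sha(J_0(N)/\cR)=0$.}

From now on CM is allowed, and the torsors need not be locally trivial.

{\bf Corollary 2.} {\em Let $A/F$ be modular, and let $L/F$ be a finite solvable
extension which is totally real or CM. A torsor under $A$ over $L$ has a point
over a solvable extension of $F$ in each of the following cases:

{\rm(i)} $A$ does not have potentially good reduction everywhere;

{\rm(ii)} $[F:\Q]$ is odd and the torsor has odd order;

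{\rm(iii)} $A$ is a uniformized elliptic curve.}

{\bf Corollary 3.} {\em Let $C$ be a genus one curve over a totally real field
$F$, with modular Jacobian. If $[F:\Q]$ is odd, or if the $j$-invariant is not an
algebraic integer, then $C$ has a point over a solvable extension of $F$.}

Modularity is known for $[F:\Q]\le3$ \cite{BCDT,FLS,DNS}. Le Hung has announced
it for all totally real fields (see \cite[Remark 1.1]{MPV}). That result would
remove the modularity hypothesis from Corollary 3; it is not used below.

{\bf Corollary 4.} {\em Let $L$ be a solvable extension of $\Q$ which is totally
real or CM, for instance a cyclotomic field. Let $A$ be any elliptic curve over
$\Q$, or $J_0(N)$ with $N$ squarefree. Every torsor under $A$ over $L$ has a
solvable point.}

\Part{C -- PROOFS}

\Sec{I. Proof of the main theorem: preliminaries}

We write $G_k$ for the absolute Galois group of $k$, and fix a complex
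conjugation $\tau\in G_F$. It acts on $\Gal(\cR/K)$ by inversion. Characters of
$\Gal(\cR/K)$ and of its quotients are always of finite order. The symbol $\Map$
denotes locally constant functions.

Let $B$ be an abelian variety over a totally imaginary number field $k$, and $Q$
a finite set of finite places. The Selmer group $\Sel^Q$ has no condition at $Q$,
while the classes of $\Sel_Q$ are locally zero at $Q$. We use three forms of
Poitou--Tate duality \cite[Ch.~VIII]{NSW}, \cite[Ch.~I]{Mi}.

(D1) $\Sha^2(k,B[m])$ is dual to $\Sha^1(k,B^\vee[m])$, restriction being adjoint
to corestriction.

(D2) The image of $H^1(k,B[m])$ in $\bigoplus_{w\notin Q}H^1(k_w,B)[m]$ is the
orthogonal complement of $\Sel_Q(k,B^\vee[m])$.

(D3) If $\mathcal L_w$ are the local conditions defining $\Sel^Q$, then
$$\frac{|\Sel^Q(k,B[m])|}{|\Sel_Q(k,B^\vee[m])|}
=\frac{|B(k)[m]|}{|B^\vee(k)[m]|}\prod_w\frac{|\mathcal L_w|}{|B(k_w)[m]|}.$$

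We also need the following fact.
\begin{equation}\label{loc}
\text{If $w$ is a place of $K$ split over $F$, then }\cR K_w=K_w^{ab}.
\end{equation}
Indeed, by the Grunwald--Wang theorem, a character of finite order of $K_w^\times$
is the component of an id\`ele class character $\psi$ of finite order which is
trivial at $\bar w$ and above $\Sigma$. Then $t\mapsto\psi(t/\bar t)$ is a
character of $\Gal(\cR/K)$ with the same component at $w$.

\Step{(1) It is enough to bound the exponent of $\Sha(A/\cR)[p^\infty]$:}

{\bf Lemma 1.} {\em For any abelian variety $A/K$, the group $\Sha(A/\cR)$ is
$p$-divisible.}

\emph{Proof.} Put $K'=K(A[p],\mu_p)$. For a layer $H$ containing $K'\cap\cR$, let
$$I(H)=H^1(K'H/H,A^\vee[p])\subset H^1(H,A^\vee[p]).$$
Restriction $I(H)\to I(H')$ to a larger layer is bijective. Hence corestriction
kills $I(H')$ when $p$ divides $[H':H]$, and such layers $H'$ exist by
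\eqref{loc}. Call a place of $H$ \emph{auxiliary} if it has local degree one over
$\Q$ and splits completely in $K'H$. By \v Cebotarev's theorem, a class of
$H^1(H,A^\vee[p])$ which vanishes at all auxiliary places lies in $I(H)$.

Let $c\in\Sha(A/H)$, and take layers $H\subset H'\subset H''$ with both degrees
divisible by $p$. The obstruction to dividing $c$ by $p$ in $H^1(H,A)$ lies in
$\Sha^2(H,A[p])$. It dies in $H'$ by (D1), because
$\Sha^1(H',A^\vee[p])\subset I(H')$. So $c=pc'$ with $c'\in H^1(H',A)$, and the
local components of $c'$ are killed by $p$. Over $H''$ these components are
orthogonal to the Selmer classes in $I(H'')$, whose corestriction is zero.

Choose a finite set $Q$ of auxiliary places of $H''$ with
$\Sel_Q(H'',A^\vee[p])\subset I(H'')$. By (D2), we can modify $c'$ by a class from
$H^1(H'',A[p])$ so that it is locally trivial outside $Q$; still $pc'=c$. At
$w\in Q$ we have $H''_w=K_w$, the place is split over $F$, and $c'_w$ comes from
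$\Hom(G_{K_w},A[p])$. So $c'_w$ dies in $\cR$ by \eqref{loc}, and
$c'\in\Sha(A/\cR)$. \hfill$\square$

A $p$-divisible group killed by a power of $p$ is zero. So it is enough to prove
that $\Sha(A/\cR)[p^\infty]$ has finite exponent. This property is invariant
under isogeny, and we may suppose that the ring of integers $O_M$ acts on $A$.

Fix a prime $\p\mid p$ of $M$. Let $\Phi=M_\p$, with ring of integers $\cO$, and
embed $\overline M$ in $\overline\Phi$. Put $T=T_\p A$, $V=T\otimes\Q$ and
$W=V/T$. The determinant of $T$ is the cyclotomic character. We shall find an
integer $a$ such that $p^{2a}\Sel(\cR,W)$ consists of Kummer classes of points.

\Step{(2) CM points and good characters:}

Let $\mathbb B$ be the quaternion algebra over $F$ ramified at $\Sigma$ and at all
real places but one. Embed $K$ in $\mathbb B$, and consider the $F$-groups
$\bG=\mathbb B^\times/F^\times$ and $\bT=K^\times/F^\times$. The group $\bT(F)$ is
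discrete and cocompact in $\widehat\bT$. For a compact open subgroup
$U\subset\widehat\bG$, let $X_U$ be the Shimura curve whose complex points, apart
from possible cusps, are
$$\bG(F)\backslash\big((\mathbb C\smallsetminus\mathbb R)\times\widehat\bG/U\big).$$
It is connected over $F$. Let $z$ be a fixed point of $\bT(F)$; its stabilizer in
$\bG(F)$ is $\bT(F)$. The points $[z,g]$ are defined over $K^{ab}$. We normalize
reciprocity so that $t\in\widehat\bT$ sends $[z,g]$ to $[z,tg]$.

Using the Hodge class, we view the elements of
$\varinjlim_U\Hom_F(\mathrm{Jac}\,X_U,A)\otimes\Q$ as rational multiples of
morphisms $X_U\to A$. This space is a model over $M$ of the Jacquet--Langlands
transfer of $\pi$ to $\widehat\bG$ \cite[\S3.2]{YZZ}. Let $\Pi$ be its subspace
fixed by $\prod_{v\in\Sigma}\bT(F_v)$. We get an $M$-linear map
$$y:\Pi\to A(\cR)\otimes\Q,\qquad y(f)=f([z,1]),\qquad y(tf)=t\,y(f).$$

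\emph{Definition:} A character $\chi$ of $\Gal(\cR/K)$ is \emph{good} if
$\chi^2\ne1$ and $\chi$ occurs in $y(\Pi)\otimes_M\overline M$. The set of good
characters is stable under $\Gal(\overline M/M)$.

Let $P\notin\Sigma$ be a place of $F$ above $p$, and let $\widehat\bT^P$ be the
part of $\widehat\bT$ away from $P$. A \emph{$P$-tower} is a subextension of
$\cR/K$ with group $\cG=\widehat\bT/\bT(F)J$, where $J$ is compact open in
$\widehat\bT^P$ and contains $\bT(F_v)$ for $v\in\Sigma$. A small open subgroup of
$\bT(F_P)$ embeds in $\cG$ with open image. So $\cG=\cG_0\times\Gamma$, with
$\cG_0$ finite and $\Gamma\simeq\Z_p^{[F_P:\Q_p]}$. Every layer lies in a
$P$-tower. The following is proved in the Appendix.

{\bf Proposition.} {\em Let $\cG$ be the group of a $P$-tower.

{\rm(i)} An element of $\cO[[\cG]]$ killed by all good characters of $\cG$ is zero.

{\rm(ii)} If $F=\Q$, all but finitely many characters of $\cG$ are good.}

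\Step{(3) Reduction to a twist having only good characters:}

Call \emph{packet} a finite non-empty set $Z$ of good characters which is stable
under $\Gal(\overline M/M)$. Let $H$ be a layer such that $Z$ factors through
$G=\Gal(H/K)$. Let $e_Z\in M[G]$ be the sum of the idempotents $e_\chi$ for
$\chi\in Z$, and $A_Z\subset\Res_{H/K}A$ the image of $|G|e_Z$. This abelian
variety does not depend on $H$. Its $\p$-primary torsion is
$W_Z=W\otimes_\cO\Lambda_Z$, where $\Lambda_Z$ is the lattice of $\cO$-valued
functions on $G$ which are linear combinations of elements of $Z$.

The dual of $\Map(\cG,\Phi/\cO)$ is $\cO[[\cG]]$. So part (i) of the Proposition
says that
\begin{equation}\label{dense}
\Map(\cG,\Phi/\cO)=\bigcup_Z\Lambda_Z\otimes\Phi/\cO,
\end{equation}
where $Z$ runs over the packets of characters of $\cG$. Therefore
$\mathbf W=\Map(\Gal(\cR/K),W)$ is the union of all the $W_Z$. By Shapiro's lemma,
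$$H^1(\cR,W)=H^1(K,\mathbf W)=\varinjlim_ZH^1(K,W_Z).$$

{\bf Lemma 2.} {\em Every element of $\Sel(\cR,W)$ comes from $\Sel(K,W_Z)$ for
some packet $Z$.}

\emph{Proof.} The element comes from some $H^1(K,W_Z)$. There it satisfies the
local condition of $A_Z$ outside a finite set of places, and enlarging $Z$
preserves this. For a place $v$ of $K$ write $H_v=H\otimes_KK_v$, and put
$$\cP_v=\varinjlim_HA(H_v)\otimes_{O_M}\Phi/\cO\ \subset\
H^1(K_v,\mathbf W)=\varinjlim_ZH^1(K_v,W_Z).$$
Let $\cP'_v\subset\cP_v$ be the union of the images of the groups
$A_Z(K_v)\otimes_{O_M}\Phi=e_Z(A(H_v)\otimes_{O_M}\Phi)$. It suffices to show that
$\cP'_v=\cP_v$. Both groups are zero unless $v\mid p$, which we now suppose.

\emph{Case} (a). Choose $P\notin\Sigma$ above $p$ and not below $v$. Let
$x\in A(H_v)$ and $\alpha\in\Phi/\cO$, and take a $P$-tower $H_\infty\supset H$.
The inertia group of $v$ in this tower is finite. After enlarging $H$, we may
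suppose that $H_\infty/H$ is unramified above $v$. Multiplying $x$ by an integer
and dividing $\alpha$ by it, we may suppose that $x$ lies in the kernel of
reduction of the N\'eron model. Let $p^k$ kill $\alpha$.

By \eqref{dense}, the characteristic function of $\Gal(H_\infty/H)$ is congruent
modulo $p^k$ to some $\phi\in\Lambda_Z$, where $Z$ factors through a layer
$H'\supset H$ of the tower. In an unramified extension the norm is surjective on
kernels of reduction, so $x$ is the norm of some $x'\in A(H'_v)$. Then
$$x\otimes\alpha=\theta\,(x'\otimes\alpha),\qquad
\theta=\sum_{g\in\Gal(H'/K)}\phi(g)g^{-1}.$$
As $\theta=e_Z\theta$, this element lies in $\cP'_v$.

\emph{Case} (b). Let $x\in\cP_v$ be defined over a $p$-tower $H_\infty$ with group
$\cG$. The inertia group of $v$ is open in $\cG$, so the localizations of
$H_\infty$ above $v$ are deeply ramified and have finite residue field. Let
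$V^\circ\subset V$ be the smallest $G_{K_v}$-stable subspace such that inertia acts
on $V/V^\circ$ through a finite group, and $W^\circ$ its image in $W$. Over a
deeply ramified field, the Kummer image is the image of $H^1(\,\cdot\,,W^\circ)$
\cite[Prop.~4.3]{CG}. So for some $k$ the class $x$ comes from
$$x'\in H^1\big(K_v,\Map(\cG,W^\circ[p^k])\big).$$

Take $\gamma\ne1$ in $\Gamma$, so close to $1$ that every character which is not
good is trivial on $\gamma$. This is possible by part (ii) of the Proposition. The
operator $\gamma-1$ then sends the Kummer classes of the tower into $\cP'_v$. So it
is enough to divide $x'$ by $\gamma-1$, with coefficients in $W^\circ[p^k]$ or in
$W^\circ$. This operator is surjective on $\Map(\cG,W^\circ[p^k])$. If $H^\gamma$
is the fixed field of $\gamma$, the obstruction therefore lies in
$$\bigoplus_{w\mid v}H^2(H^\gamma_w,W^\circ[p^k]).$$

Suppose that $A$ has good reduction at $p$. By the Weil bounds for the crystalline
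Frobenius, $\Q_p(1)$ is not a subquotient of $V$ over any finite extension of
$K_v$. By local duality $H^2(H^\gamma_w,W^\circ)=0$, and we are done.

Otherwise $p$ splits in $K$. Choose $s$ such that the norm element of any cyclic
group of order $p^s$, acting on a group of order $|W^\circ[p^k]|$, is zero. By
local duality, restriction to a cyclic extension of degree $p^s$ kills
$H^2(\,\cdot\,,W^\circ[p^k])$. By \eqref{loc} there is a $p$-tower
$\widetilde H_\infty\supset H_\infty$ whose residue degree over $H_\infty$ above
$v$ is divisible by $p^s$. Choose $\tilde\gamma$ as above for this larger tower,
and inside the inertia group. Let $\gamma$ be its image in $\cG$. The obstruction
for $\tilde\gamma$ is the restriction of the obstruction for $\gamma$. The local
extensions of $\widetilde H^{\tilde\gamma}/H^\gamma$ contain the unramified
extension of degree $p^s$, so this restriction is zero. \hfill$\square$

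Hypotheses (a) and (b) will not be used again.

\Sec{II. Proof of the main theorem: building the extension}

\Step{(4) The integer $a$:}

By Bogomolov's theorem \cite{Bg}, some $h\in G_K$ acts on $T_pA$ as a homothety of
infinite order. Then $h_0=h\tau h\tau$ lies in $G_\cR$ and acts as a scalar
$u\in\Z_p^\times$ with $u\ne1$.

Since $A$ has no CM, $V$ is not induced. Since its Hodge--Tate weights are
distinct, it is not a twist of a representation with finite image. So $V$ is
absolutely irreducible on every open subgroup, and the image of the commutator
subgroup of $G_K$ is Zariski dense in $\mathrm{SL}_2$ over $\Phi$. In a basis where
$\tau=\mathrm{diag}(1,-1)$, one has $\det(h^{-1}\tau h\tau-1)=-4h_{12}h_{21}$ on
$\mathrm{SL}_2$. Hence there is $h_1\in G_\cR$ with
$d=\det(h_1^{-1}\tau h_1\tau-1\mid V)\ne0$.

We fix $a$ with $p^a\in(u-1)d\,\cO$. Then $p^a$ kills $A(\cR)[p^\infty]$. The
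integer $a$ is chosen before any packet.

For a layer $H$ with group $G$, let $\cN=G_{H(A[p^\infty])}$, a normal subgroup of
$G_F$. If $\cN$ acts trivially on a $G_K$-module $Y$, a class $s\in H^1(K,Y)$
restricts to a $G_K$-equivariant homomorphism $\cN\to Y$. We put
$$s^\natural(g)=s\big((\tau g)^2\big)=s(\tau g\tau)+s(g)\qquad(g\in\cN).$$

{\bf Lemma 3.} {\em Let $Y=(T/p^j)\otimes_\cO\Lambda$ for an $\cO[G]$-lattice
$\Lambda$. If $s\in H^1(K,Y)$ and $s^\natural=0$, then $p^as=0$.}

\emph{Proof.} Apply $s(\tau g\tau)=-s(g)$ to $g$ and to $h_1gh_1^{-1}$. This gives
$\tau h_1\tau\,s(g)=h_1s(g)$. As $G_\cR$ acts trivially on $\Lambda$, we get
$d\,s(g)=0$. So $ds$ comes from $H^1(G_K/\cN,Y)$. This group is killed by $u-1$,
because $h_0$ is central in $G_K/\cN$ and acts on $Y$ as $u$. \hfill$\square$

\Step{(5) Kolyvagin's classes:}

Fix a packet $Z$. Choose $f\in\Pi$ with $e_\chi y(f)\ne0$ for all $\chi\in Z$; this
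excludes only finitely many proper subspaces of $\Pi$. Choose $U=\prod U_v$ fixing
$f$, with $U_v\supset\bT(F_v)$ for $v\in\Sigma$. At two places $v\notin\Sigma$,
take $U_v$ so small that it meets the finite group $\bT(F)_{\rm tors}$ trivially.
From now on $H$ is the layer with group
$G=\widehat\bT/\bT(F)(\widehat\bT\cap U)$. The characters of $Z$ factor through $G$.

Let $S$ be a finite set of places of $F$ which contains $\Sigma$, the places above
$p$, those of bad reduction and those ramified in $K$. We take it so large that for
$v\notin S$ the group $U_v$ is $\PGL_2(O_v)$ and contains the maximal compact
subgroup of $\bT(F_v)$. For $\ell\notin S$, let $q_\ell$ be its norm, $T_\ell$ the
Hecke correspondence, and $a_\ell\in O_M$ the trace of Frobenius.

Multiplying $f$ by a non-zero integer, we make it a morphism $X_U\to A$ with
$f\circ T_\ell=a_\ell f$ for all $\ell\notin S$. Indeed, the differences are locally
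constant, with values in the finite torsion group of $A$ over the field of
definition of the components of $X_U$. Multiplying again by $p^a$, we arrange that
$f$ maps $X_U(\cR)$ into $\mathcal A=p^aA(\cR)$, which has no $p$-torsion.

A prime $\ell\notin S$ is a \emph{Kolyvagin prime of level $n$} if its Frobenius in
$K(A[p^n])/F$ is conjugate to $\tau$. It is then inert in $K$, and $p^n$ divides
$q_\ell+1$ and $a_\ell$. Let $m$ be a squarefree product of such primes. Put
$$x_m=\Big[z,\prod_{\ell\mid m}\mathrm{diag}(\varpi_\ell,1)\Big],\qquad
H_m=K(x_m)\subset\cR,\qquad y_m=f(x_m),$$
where $\varpi_\ell$ is a uniformizer. By the choice of $U$, the extension $H_m/H$ is
unramified outside $m$. Its group is the product of the inertia groups at the primes
$\ell\mid m$. These are cyclic of order $q_\ell+1$, and we fix generators
$\sigma_\ell$. The place of $K$ above $\ell$ splits completely in $H_{m/\ell}$. One
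has the norm and congruence relations \cite[4.8, 4.9]{Ne}
$$\mathrm{Tr}_{H_m/H_{m/\ell}}\,y_m=a_\ell\,y_{m/\ell},\qquad
\tilde y_m=\Fr\,\tilde y_{m/\ell}.$$
Here the tilde is reduction at any place above $\ell$, and $\Fr$ is the Frobenius
endomorphism of $A$ modulo $\ell$.

Put $D_m=\prod_{\ell\mid m}\sum_{i=1}^{q_\ell}i\sigma_\ell^i$ and $y'_m=D_my_m$. Then
\begin{equation}\label{der}
(\sigma_\ell-1)y'_m=(q_\ell+1)D_{m/\ell}\,y_m-a_\ell\,y'_{m/\ell}.
\end{equation}
So for $\sigma\in G_H$ the point $(\sigma-1)y'_m$ is uniquely divisible by $p^n$ in
$\mathcal A$. Choose $r_m\in A(\overline K)$ with $p^nr_m=y'_m$. As in \cite{Gs},
the cocycle
$$\kappa_m(\sigma)=(\sigma-1)r_m-\frac{(\sigma-1)y'_m}{p^n}$$
defines a class of $H^1(H,A[p^n])$, which over $H_m$ is the Kummer class of $y'_m$.
At a place $w\nmid m$, its image in $H^1(H_w,A)$ dies in an unramified extension.
That image is therefore killed by the order of the geometric component group
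\cite[I.3.8]{Mi}. After a last multiplication of $f$, independent of $m$ and $n$,
the class $\kappa_m$ satisfies the Selmer condition at every $w\nmid m$.

Let $\ell\mid m$, and fix a place of $\overline F$ above $\ell$. Let $\varphi\in G_F$
be a Frobenius there, and $\sigma$ an inertia element lifting $\sigma_\ell$. Then
\begin{equation}\label{fs}
\kappa_m(\sigma)=\varphi\,\kappa_{m/\ell}(\varphi^2).
\end{equation}
To see this, let $\tilde y$ be the reduction of $y'_{m/\ell}$, which is fixed by
$\Fr^2$. By \eqref{der} and the congruence relation, $\kappa_m(\sigma)$ reduces to
$\big(\frac{a_\ell}{p^n}-\frac{q_\ell+1}{p^n}\Fr\big)\tilde y$. On the other hand,
$\kappa_{m/\ell}(\varphi^2)$ reduces to
$$(\Fr^2-1)\tilde r_{m/\ell}
=\Big(\frac{a_\ell}{p^n}\Fr-\frac{q_\ell+1}{p^n}\Big)\tilde y.$$
Applying $\Fr$ gives \eqref{fs}, since reduction is injective on $A[p^n]$.

We now project to the $\p$-part and view $\kappa_m$ in $H^1(K,\Map(G,T/p^n))$.
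Formula \eqref{fs} holds at all places above $\ell$. So it remains true in
$\Map(G,T/p^n)$, with $\varphi$ acting on the values of the functions.

Let $\Phi'/\Phi$ be generated by the values of the characters in $Z$, with ring of
integers $\cO'$. For $\chi\in Z$ put
$$T_\chi=\Map(G,T)\otimes_{\cO[G],\chi}\cO'\simeq T\otimes\cO'(\chi^{-1}),\qquad
V_\chi=T_\chi\otimes\Q.$$
Let $\kappa_{m,\chi}\in H^1(K,T_\chi/p^n)$ be the image of $\kappa_m$.

\Step{(6) Two conditions on the auxiliary primes:}

Put $Y_j=W_Z[p^j]$. Its Cartier dual $Y_j^*$ is the $\p$-part of $A_Z^\vee[p^j]$,
and has the form required in Lemma 3. Let $\ell_0,\dots,\ell_t$ be distinct
Kolyvagin primes of level $n$, with Frobenius elements $\varphi_i$. Let $Q$ be the
set of the $t+1$ places of $K$ above them. We impose the following conditions.
\begin{itemize}
\item[(C1)] For every $j\le n$, the group $\Sel_Q(K,Y_j^*)$ is killed by $p^a$.
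\item[(C2)] For $1\le i\le t$ and $\chi\in Z$, the determinant of the two vectors
$\kappa_{1,\chi}(\varphi_i^2)$ and $\kappa_{\ell_0,\chi}(\varphi_i^2)$ divides $p^b$
in $\cO'/p^n$.
\end{itemize}
In Section (9) we find integers $t\ge1$ and $b$ such that these primes exist for
infinitely many $n$. Until then $n$ runs through these values, and ``bounded'' means
bounded independently of $n$. The principalizing field will be
$H_{\ell_0\cdots\ell_t}$.

\Step{(7) Kolyvagin's classes span a subgroup of bounded index:}

We first bound $\Sel^Q(K,Y_n)$ from above by the $\p$-part of (D3). Each place of $Q$
contributes $|Y_n|$, and the other finite places prime to $p$ contribute $1$. The
Lie algebra of $A_Z$ has dimension $[K:\Q]\,|Z|$ over $M$, so the places above $p$
contribute $|Y_n|^{[K:\Q]/2}$ together. This cancels the contribution of the complex
places. The global torsion terms are bounded.

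The order of $\Sel_Q(K,Y_n^*)$ is bounded too. Indeed, by (C1) this group maps, with
bounded kernel, to the finite group $\Sel(K,A_Z^\vee[p^\infty])[p^a]$. Hence
\begin{equation}\label{up}
|\Sel^Q(K,Y_n)|\,/\,|Y_n|^{t+1}\quad\text{is bounded.}
\end{equation}

Next, let $\mathcal I=|G|e_Z\cO[G]$, a free $\cO$-module of rank $|Z|$. Its elements
map $\Map(G,T/p^n)$ to $Y_n$. They respect the Selmer conditions, being induced
modulo $p^n$ by homomorphisms $\Res_{H/K}A\to A_Z$. Let $m$ run through the $2t+2$
values $1$, $\ell_0$, $\ell_i$, $\ell_0\ell_i$ with $1\le i\le t$, and consider
$$\iota:(\mathcal I/p^n)^{2t+2}\longrightarrow\Sel^Q(K,Y_n),\qquad
(\theta_m)\longmapsto\sum_m\theta_m\kappa_m.$$
Its source has order exactly $|Y_n|^{t+1}$.

Let $(\theta_m)$ be in the kernel, and let $\chi\in Z$. Then
$\sum_m\chi(\theta_m)\kappa_{m,\chi}=0$. Evaluate this on inertia at $\ell_i$, for
$i\ge1$. Only two of the classes can be ramified there, and \eqref{fs} gives
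$$\chi(\theta_{\ell_i})\,\kappa_{1,\chi}(\varphi_i^2)
+\chi(\theta_{\ell_0\ell_i})\,\kappa_{\ell_0,\chi}(\varphi_i^2)=0.$$
By (C2), $p^b$ kills both coefficients in $\cO'/p^n$. Now multiply the original
relation by $p^b$ and evaluate it at $\varphi_1^2$. By (C2) again, $p^{2b}$ kills
$\chi(\theta_1)$ and $\chi(\theta_{\ell_0})$.

The characters of $Z$ embed $\mathcal I\otimes\cO'$ in $\cO'^{\,Z}$ with finite
cokernel. So the kernel of $\iota$ has bounded exponent, and hence bounded order.
With \eqref{up}, this shows that \emph{the cokernel of $\iota$ has bounded order}.

\Step{(8) The class principalizes:}

Let $x\in\Sel(K,W_Z)$, and lift it to $\Sel(K,Y_k)$ for some $k$. Take $n>k$, put
$j=n-k$, and consider the exact sequence
$$0\longrightarrow Y_j\longrightarrow Y_n\xrightarrow{\ p^j\ }Y_k\longrightarrow0.$$
Local Kummer classes lift, so the obstruction to lifting $x$ lies in
$\Sha^2(K,Y_j)$. This group is killed by $p^a$, by (D1) and (C1). So $p^ax$ lifts to
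some $x'\in H^1(K,Y_n)$.

The images of $x'$ in the groups $H^1(K_v,A_Z)$ are killed by $p^j$. By (C1), those
of $p^ax'$ are orthogonal to $\Sel_Q(K,Y_j^*)$. By (D2), we can modify $p^ax'$ by a
class from $H^1(K,Y_j)$ to get a class $x''\in\Sel^Q(K,Y_n)$. In $H^1(K,W_Z)$ we have
$$p^{2a}x=p^{n-k}x''.$$
For $n$ large enough, $p^{n-k}$ kills the cokernel of $\iota$. Then $p^{2a}x$ is a
combination of the classes $\kappa_m$. Over $H_{\ell_0\cdots\ell_t}$ it is the Kummer
class of $\sum_m\theta_my'_m\otimes p^{-n}$, for suitable $\theta_m$.

Since $a$ does not depend on $Z$, Lemma 2 shows that $p^{2a}$ kills
$\Sha(A/\cR)[\p^\infty]$. By Section (1), this proves the Main Theorem, granted the
existence of the primes $\ell_i$.

It follows that $\Sel(\cR,W)=A(\cR)\otimes_{O_M}\Phi/\cO$ is divisible, hence equal to
$p^{2a}\Sel(\cR,W)$. So this Selmer group is generated over $\cO$ by the Kummer
classes of the images of CM points.

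\Step{(9) Existence of the auxiliary primes:}

We use \v Cebotarev's theorem in the following form. Given $n$, an element
$g\in\cN$ and finitely many classes $s$ with coefficients in the modules $Y_j^*$
($j\le n$) or $T_\chi/p^n$, there are infinitely many Kolyvagin primes of level $n$
having a Frobenius $\varphi$ with
\begin{equation}\label{ceb}
s(\varphi^2)=s^\natural(g)\quad\text{for all these $s$,}\qquad
\varphi=\tau\ \text{ on }A[p^n].
\end{equation}
It is enough to take $\varphi$ close to $\tau g$.

Fix a non-principal ultrafilter on the positive integers. A sequence of elements of
the groups $T_\chi/p^n$ has a limit along it in the compact group $T_\chi$. Put
$\mathbf N=\prod_n\cN$, with the diagonal action of $G_F$ by conjugation. A sequence
of classes $s_n\in H^1(K,T_\chi/p^n)$ defines a $G_K$-equivariant homomorphism
$$\mathbf s:\mathbf N\to V_\chi,\qquad\mathbf s((g_n))=\lim s_n(g_n).$$
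We define $\mathbf s^\natural$ as before.

{\bf Lemma 4.} {\em For each $\chi\in Z$, let
$\mathbf s_{1,\chi},\dots,\mathbf s_{r,\chi}$ be such homomorphisms, linearly
independent over $\Phi'$, and let $\Delta_\chi$ be a non-zero polynomial on
$V_\chi^r$. For every $\mathbf g\in\mathbf N$ there is $\mathbf h\in\mathbf N$ such that
$$\Delta_\chi\big(\mathbf s^\natural_{1,\chi}(\mathbf g\mathbf h^p),\dots,
\mathbf s^\natural_{r,\chi}(\mathbf g\mathbf h^p)\big)\ne0\quad\text{for all }\chi\in Z.$$}

\emph{Proof.} Let $\tau$ act on $V\otimes\Phi'$ through $V$. The map
$$\mathbf h\longmapsto\big(\mathbf s_{i,\chi}(\mathbf h),\
\tau\,\mathbf s_{i,\chi}(\tau\mathbf h\tau)\big)_i\in V_\chi^r\oplus V_{\chi^{-1}}^r$$
is $G_K$-equivariant. The representations $V_\chi$ and $V_{\chi^{-1}}$ are absolutely
irreducible. They are not isomorphic, since $\chi^2\ne1$ and $V$ is absolutely
irreducible on $G_H$. By Schur's lemma and linear independence, the image of this map
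spans the whole space. So the image of $(\mathbf s^\natural_{i,\chi})_i$ spans
$V_\chi^r$.

Let $\Psi:\mathbf N\to\bigoplus_\chi V_\chi^r$ be the homomorphism formed by all the
$\mathbf s^\natural_{i,\chi}$, and $\mathcal E$ the span of its image. Each
$\Delta_\chi$ is non-zero on $\mathcal E$, hence so is their product. In
characteristic zero, a subgroup which spans a vector space is Zariski dense in it. So
the coset $\Psi(\mathbf g)+p\Psi(\mathbf N)$ is dense in $\mathcal E$.
\hfill$\square$

\emph{Choice of $\ell_0$.} Let $\mathbf s_{1,\chi}$ be defined by the classes
$\kappa_{1,\chi}$ of all levels. On the diagonal $\cN\subset\mathbf N$ it is the
restriction of the $\chi$-component of the Kummer class of $y(f)$. It is non-zero,
because $e_\chi y(f)\ne0$ and $H^1(G_K/\cN,V_\chi)$ is killed by $u-1$. By Lemma 4
with $r=1$, there is $\mathbf g_0=(g_{0,n})$ with
$\mathbf s^\natural_{1,\chi}(\mathbf g_0)\ne0$ for all $\chi\in Z$. For each $n$,
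choose $\ell_0$ by \eqref{ceb} for $g_{0,n}$ and the classes $\kappa_{1,\chi}$.

Let $\mathbf s_{2,\chi}$ be defined by the resulting classes $\kappa_{\ell_0,\chi}$.
Let $\boldsymbol\sigma\in\mathbf N$ be the sequence of inertia elements lifting the
$\sigma_{\ell_0}$. By \eqref{fs},
$$\mathbf s_{1,\chi}(\boldsymbol\sigma)=0,\qquad
\mathbf s_{2,\chi}(\boldsymbol\sigma)=\tau\,\mathbf s^\natural_{1,\chi}(\mathbf g_0)\ne0.$$
So $\mathbf s_{1,\chi}$ and $\mathbf s_{2,\chi}$ are linearly independent.

\emph{Choice of $\ell_1,\dots,\ell_t$.} Let $\mathcal S$ be the group of the
homomorphisms $s^\natural$, for $s\in\Sel(K,\bigcup_jY_j^*)$. It is cofinitely
generated over $\Z_p$, so $\mathcal S[p]$ is finite. Choose $g_1,\dots,g_t\in\cN$,
with $t\ge1$, such that no non-zero element of $\mathcal S[p]$ vanishes on all of
them. This stays true when each $g_i$ is multiplied by a $p$th power. Evaluation at
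such a family is then injective on the whole of $\mathcal S$.

Apply Lemma 4 with $r=2$, with the determinant, and with the constant sequence $g_i$.
We get a sequence $\mathbf g_i=(g_{i,n})=g_i\mathbf h_i^p$ at which all the
determinants are non-zero. For each $n$, choose new distinct primes $\ell_i$ by
\eqref{ceb}, for $g_{i,n}$ and for the following classes: $\kappa_{1,\chi}$,
$\kappa_{\ell_0,\chi}$, and the elements of the finite groups $\Sel(K,Y_j^*)$ with
$j\le n$.

If $s\in\Sel_Q(K,Y_j^*)$, then $s^\natural$ vanishes at $g_{1,n},\dots,g_{t,n}$. So
$s^\natural=0$, and Lemma 3 gives (C1). The finitely many determinants in (C2) have
non-zero limits. If $p^b$ is a common multiple of these limits, (C2) holds for all $n$
in a set of the ultrafilter, which is infinite. The proof of the Main Theorem is
complete.

\Sec{III. Proofs of corollaries}

Corollary 1 is case (b) with $\Sigma$ empty. For $N$ squarefree, $J_0(N)$ is isogenous
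to a product of modular abelian varieties. Each has a place of multiplicative
reduction, hence no CM. By Lemma 1, the vanishing of $\Sha$ over $\cR$ is invariant
under isogeny.

For Corollary 2, let $\Omega$ be the maximal solvable extension of $F$. We must show
that $c\in H^1(L,A)$ dies in $\Omega$, and we may suppose that $c$ is killed by a prime
power $p^k$. If $F(A[p^k])\subset\Omega$ there is nothing to prove, because then
$H^1(\Omega,A[p^k])=0$. This disposes of varieties with CM, and of elliptic curves when
$p\le3$. So we suppose that $A$ has no CM, and that $p\ge5$ in case (iii).

We use three known facts.
\begin{itemize}
\item $A$ is modular over every totally real number field between $F$ and $\Omega$.
This follows from solvable base change to the Galois closure and solvable descent
\cite[Lemma 2.2.2]{BLGGT}.
\item Galois extensions of finitely many completions of a number field are the
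completions of a solvable Galois extension \cite[Lemma 4.1.2]{CHT}. So a torsor over a
totally real field becomes trivial at all finite places in a totally real solvable
extension.
\item If $\pi_v$ is a discrete series of $\PGL_2(F_v)$, its Jacquet--Langlands transfer
has a non-zero vector fixed by $K_v^\times$ for some quadratic field extension
$K_v/F_v$ \cite{Wa}. For a twist of the Steinberg representation this is immediate, the
transfer being a character of order at most $2$ of the reduced norm.
\end{itemize}

\Step{(10) The locally trivial case:}

Let $F_2\subset\Omega$ be a totally real number field over which $A$ is uniformized.
Let $c\in H^1(F_2,A)[p^\infty]$ be trivial at all finite places. We claim that $c$ dies
in $\Omega$.

If $[F_2:\Q]$ is even, fix a finite place at which the automorphic representation is a
discrete series. Replace $F_2$ by a cyclic cubic extension in which this place and the
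places above $p$ split. There are now at least three places above $p$. Take $\Sigma$
empty if the degree is odd, and equal to one discrete series place if it is even. By
the third fact and weak approximation, there is a Heegner datum $(K,\Sigma)$ over $F_2$.
Case (a) of the Main Theorem applies, and $\cR\subset\Omega$.

\Step{(11) One can suppose that $L$ is totally real:}

Let $L$ be CM. The field $L(\mu_{2^\infty})$ has $2$-cohomological dimension one. So,
after replacing $L$ by some $L(\mu_{2^s})$ with $s\ge2$, we have $c=2c'$ with $c'$ of
$p$-power order. Then
$$c=(1+\tau)c'+(1-\tau)c'.$$
The two terms are restrictions of corestrictions to the maximal real subfield of $L$,
for $A$ and for its quadratic twist by $-1$ respectively. This twist satisfies the same
hypotheses as $A$. So we may suppose that $L$ is totally real.

Case (i) now follows from the second fact and Section (10). Indeed, some $\pi_v$ is a
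twist of the Steinberg representation, and this persists under base change.

\Step{(12) Descent to a field of $p$-power degree:}

In the remaining cases $p$ is odd. We reduce to classes defined over totally real fields
$F_1\subset\Omega$ with $[F_1:F]$ a power of $p$.

Put $R=\Z/p^k$, $\Lambda=\Map(\Gal(L/F),R)$ and $\Lambda^\vee=\Hom(\Lambda,R)$. Lift $c$ to
$$x\in H^1(L,A[p^k])=H^1(F,A[p^k]\otimes\Lambda).$$
Take a prime of $F$ which splits completely in $L$. By the Grunwald--Wang theorem, there
is a character $G_L\to R$ which is locally surjective at one place above this prime and
locally trivial at the others. By Shapiro's lemma it defines a class of
$H^1(F,\Lambda^\vee)$, that is, a $G_F$-set $\mathcal X$ which is a torsor under
$\Lambda^\vee$. The group $G_L$ acts on $\mathcal X$ by translations, and the local
conditions show that all translations occur. So $\mathcal X$ is the set of embeddings
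of a field $F'$ of $p$-power degree over $F$. This field lies in an abelian
$p$-extension of $L$. It is therefore totally real and contained in $\Omega$.

The affine functions on $\mathcal X$ form a submodule
$\widetilde\Lambda\subset\Map(\mathcal X,R)$. Taking linear parts gives
$$0\longrightarrow R\longrightarrow\widetilde\Lambda\longrightarrow\Lambda\longrightarrow0.$$
The cyclotomic $\Z_p$-extension of $F$ has $p$-cohomological dimension one. So over one
of its finite layers $F''$, the class $x$ lifts to
$\tilde x\in H^1(F'',A[p^k]\otimes\widetilde\Lambda)$. Consider the image of $\tilde x$ in
$$H^1\big(F'',\Map(\mathcal X,A)\big)=H^1(F'\otimes_FF'',A).$$
The factors $F_1$ of $F'\otimes_FF''$ are fields of the required kind. If the components
of this image die in $\Omega$, then all the values
$\tilde x(\xi)\in H^1(\Omega,A[p^k])$, for $\xi\in\mathcal X$, are Kummer classes. Let
$e\in\Lambda^\vee$ be evaluation at the identity. The restriction of $x$ from $L$ to
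$\Omega$ is $\tilde x(\xi+e)-\tilde x(\xi)$, so $c$ dies in $\Omega$ as well.

\Step{(13) End of the proofs:}

Let $F_1$ be as above and $c\in H^1(F_1,A)[p^\infty]$. Choose a totally real solvable
Galois extension $L_1/F$, containing $F_1$, over which $c$ is trivial at all finite
places. Let $F_2$ be the fixed field of a Hall $p'$-subgroup $\Delta$ of
$\Gal(L_1/F_1)$. Then $[F_2:F]$ is a power of $p$. Since $L_1/F_2$ is Galois of degree
prime to $p$, the class $c$ is already trivial at all finite places of $F_2$. By Section
(10), it remains to see that $A$ is uniformized over $F_2$.

This is clear if $[F:\Q]$ is odd. Otherwise, case (i) being settled, $A$ is an elliptic
curve, $p\ge5$, and some $\pi_v$ is supercuspidal. The image of inertia at $v$ has order
dividing $24$. The projective image of the Weil group is a finite non-cyclic subgroup of
$\PGL_2(\mathbb C)$, and such a group has no cyclic quotient of order greater than $3$.
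So the order of this image is prime to $p$. Now $\Delta$ is also a Hall $p'$-subgroup of
$\Gal(L_1/F)$. By Hall's theorem it contains a Hall $p'$-subgroup of some decomposition
group at $v$. So $F_2$ has a place above $v$ whose local degree is a power of $p$. At
this place the projective image is unchanged, and the representation is still
supercuspidal. This proves Corollary 2.

Corollary 3 is contained in cases (i) and (iii) with $L=F$.

For elliptic curves, Corollary 4 is case (iii) with $F=\Q$. For $J_0(N)$, take an isogeny
onto it from a product of varieties as in case (i), and let $m$ be four times its degree.
A class over $L$ lifts along this isogeny over some $L(\mu_{m^s})$, because
$L(\mu_{m^\infty})$ has cohomological dimension one at the primes dividing $m$. Then
Corollary 2 applies to each factor.

\Part{D -- APPENDIX}

We prove the Proposition of Section (2). Let
$\cG=\widehat\bT/\bT(F)J=\cG_0\times\Gamma$ be the group of a $P$-tower $H_\infty$. Let
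$\cG_{\rm rat}$ be the image of $\widehat\bT^P$ in $\cG$. It is a countable group, formed
by the classes of those $t$ with $t_P\in\bT(F)$.

{\bf Independence of CM points.}

{\bf Lemma 5.} {\em Let $f\in\Pi\otimes_M\overline M$ be non-zero and fixed by $J$. Let
$\theta=\sum_{i=1}^r\alpha_it_i$, with $r\ge1$, $\alpha_i\in\overline M^\times$, and
$t_i\in\cG$ pairwise distinct modulo $\cG_{\rm rat}$. Let $g_n\in\bG(F_P)$ tend to
infinity in $\bT(F_P)\backslash\bG(F_P)$. Then $\theta\,y(g_nf)\ne0$ for some $n$.}

\emph{Proof.} Lift the $t_i$ to $\widehat\bT$, and choose $U\supset J$ fixing $f$. After
clearing denominators, there is a finite extension $M'/M$ such that
$\alpha_i\in O_{M'}$ and $f$ is a morphism from $X_U$ to $A'=A\otimes_{O_M}O_{M'}$.

Almost all places of $K$ which are inert over $F$ split completely in $H_\infty$.
Reduction at two of them, of distinct characteristics, shows that the torsion of
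$A'(H_\infty)$ is finite. So, if the lemma fails, a non-zero multiple of the morphism
$$\Theta:X_U^r\to A',\qquad(x_i)\mapsto\sum_i\alpha_if(x_i)$$
vanishes at all the points $x^{(n)}=([z,t_ig_n])_i$.

The Andr\'e--Oort conjecture holds for $X_U^r$, which is of abelian type \cite{Ts}: the
Zariski closure of a set of special points is a finite union of special subvarieties.
Let $Y$ be a component of the closure of the $x^{(n)}$ which contains $x^{(n)}$ for
infinitely many $n$. We keep only these $n$. A special subvariety of $X_U^r$ is a whole
connected component, unless one coordinate is constant on it or two coordinates are
linked on it by a Hecke correspondence. A constant coordinate would keep $g_n$ bounded
modulo $\bT(F_P)$, which is excluded.

Suppose that the coordinates $i\ne j$ are linked. The stabilizer of $z$ is $\bT(F)$, so
there are $\delta_n\in\bT(F)$ such that the elements
$$g_n^{-1}s_ng_n,\qquad s_n=\delta_nt_jt_i^{-1},$$
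stay in a compact subset of $\widehat\bG$. Then $s_n$ stays in a compact subset of
$\widehat\bT$. Away from $P$ this is clear, and at $P$ it follows from the invariance of
$\mathrm{tr}^2/\det$ under conjugation. As $\bT(F)$ is discrete, $s_n=s$ is constant
along a subsequence. We have $s_P\ne1$, since $t_jt_i^{-1}\notin\cG_{\rm rat}$. So $s_P$
is semisimple, and $\bT(F_P)$ has finite index in its centralizer. The map
$g\mapsto g^{-1}s_Pg$ is therefore proper on $\bT(F_P)\backslash\bG(F_P)$, which
contradicts the hypothesis on $g_n$.

Thus $Y$ is a connected component, and $\Theta$ is constant on it. So $f$ is constant on
one geometric component of $X_U$, and by Galois conjugation on all of them. This means
that $f=0$ in $\Pi\otimes_M\overline M$, a contradiction. \hfill$\square$

{\bf Test vectors.} Let $J_1$ be the maximal compact subgroup of $\widehat\bT^P$, and
$\cG_1\subset\cG_0$ its image. We have $\cG_0\cap\cG_{\rm rat}=\cG_1$. Indeed, if
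$t\in\widehat\bT^P$ and $t^m\in\bT(F)J$, the component at $P$ shows that $t^m\in J$, and
so $t\in J_1$.

Let $\chi_0$ be a character of $\cG_0$. There is a non-zero
$f\in\Pi\otimes_M\overline M$ on which $J_1$ acts through $\chi_0$, and its component at
$P$ can be prescribed. This is checked place by place, for $v\ne P$.
\begin{itemize}
\item At $v\in\Sigma$ the character is trivial, and the Heegner datum gives the vector.
\item At a split place, the Kirillov model contains every character of $O_v^\times$.
\item At a non-split place outside $\Sigma$, $\pi_v$ is a principal series. As
$\bT(F_v)$ acts simply transitively on $\mathbb P^1(F_v)$, each of its characters occurs
in $\pi_v$.
\item At almost all places the spherical vector is suitable.
\end{itemize}
Put $\theta_0=\sum_s\chi_0(s)^{-1}s$, where $s$ runs through representatives of
$\cG_0/\cG_1$. These are pairwise distinct modulo $\cG_{\rm rat}$. For $f$ as above and
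$g\in\bG(F_P)$, the point $\theta_0\,y(gf)$ is $[\cG_0:\cG_1]$ times the
$\chi_0$-component of $y(gf)$.

{\bf Proof of (i).} Suppose that a non-zero element of $\cO[[\cG]]$ is killed by all good
characters. For some $\chi_0$, its $\chi_0$-component is a non-zero power series on
$\Gamma$. By Monsky's theorem \cite[Thm.~2.6]{Mo}, the characters of finite order at
which such a series vanishes lie in a finite union of sets
$\{\chi:\chi(\gamma_i)=1\}$, with $\gamma_i\in\Gamma$ and $\gamma_i\ne1$. Add one more
element $\gamma_i$ to account for the characters with $\chi^2=1$. Then every character
of $\cG$ which extends $\chi_0$ and occurs in $y(\Pi)$ is trivial on one of
$\gamma_1,\dots,\gamma_r$.

This stays true if each $\gamma_i$ is replaced by a $\Z_p$-power of itself. Since
$\cG_0\cG_{\rm rat}$ is countable, we can choose these powers successively so that the
$2^r$ products $\prod_{i\in I}\gamma_i$ are distinct modulo $\cG_0\cG_{\rm rat}$. Then
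$$\theta=\theta_0\prod_{i=1}^r(1-\gamma_i)$$
satisfies the hypothesis of Lemma 5. But it kills $y(gf)$ for every $g\in\bG(F_P)$, which
is a contradiction.

{\bf Proof of (ii).} Here $\Gamma\simeq\Z_p$. Suppose that there are infinitely many
distinct characters $\chi_n$ which do not occur in $y(\Pi)$. We may assume that they have
the same restriction $\chi_0$ to $\cG_0$. Fix a root of unity $\zeta$ of $p$-power order,
so large that for every $j$ the roots of $X^{p^j}=\zeta$ are conjugate over
$M(\chi_0,\zeta)$.

The order of $\chi_n$ on $\Gamma$ tends to infinity. So for large $n$ there is
$t_n\in\Gamma$ with $\chi_n(t_n)=\zeta$, and $t_n\to1$. Every character $\chi$ which
extends $\chi_0$ and satisfies $\chi(t_n)=\zeta$ is conjugate to $\chi_n$ over $M$. So no
such $\chi$ occurs in $y(\Pi)$.

View the $t_n$ as non-trivial elements of $\bT(\Q_p)\subset\PGL_2(\Q_p)$ which tend to
$1$. Conjugating them into companion form, we find $g_n\in\PGL_2(\Q_p)$ with
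$$g_n^{-1}t_ng_n\longrightarrow\nu=\begin{pmatrix}0&-1\\1&2\end{pmatrix},$$
a non-trivial unipotent element. The $g_n$ tend to infinity modulo $\bT(\Q_p)$, for
otherwise a subsequence of these conjugates would tend to $1$.

The Kirillov model of $\pi_p$ contains an eigenvector of $\nu$ with eigenvalue $\zeta$. So
we can choose the test vector $f$ with $\nu f=\zeta f$. By smoothness,
$t_ng_nf=\zeta g_nf$ for large $n$. Then only characters which extend $\chi_0$ and satisfy
$\chi(t_n)=\zeta$ can occur in $\theta_0\,y(g_nf)$. This point is therefore zero for all
large $n$, contrary to Lemma 5. Since only finitely many characters of $\cG$ satisfy
$\chi^2=1$, part (ii) follows. \hfill$\square$

\end{document}
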